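\documentclass{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\Rp}{\mathcal R_p}
\newcommand{\Wdp}{\dot W^{1,p}}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\dist}{dist}

\title[Kakutani's Theorem for the $p$-Laplacian]{On Kakutani's Theorem for the $p$-Laplacian and Limits at Infinity of Sobolev Functions}
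\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p\ge 2$ and every $p$-admissible weight on $\R^d$, we construct a random curve whose hitting probabilities are comparable to the $p$-capacitary potentials. The curve describes polar sets, thin sets, regular boundary points and parabolicity for the weighted $p$-Laplacian, as Brownian motion does for the Laplacian. The construction works in every complete, unbounded geodesic space with a doubling measure and a $p$-Poincar\'e inequality.

We then find the strongest almost sure sense in which functions with a $p$-integrable gradient have a limit at infinity. The range of exponents is sharp: for $1<p<2$, no random closed subset of $\R^d$ distinguishes the sets of zero $p$-capacity from the others.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

A theorem of Uspenski\u{\i} \cite{Us} says that a function on $\R^d$ with gradient in $L^p$, $p<d$, tends to one and the same constant along almost every ray. Fefferman \cite{Fe} proved this for vertical lines. Eriksson-Bique, Koskela and Nguyen \cite{EKN} studied both statements for measures $d\mu=w\,dx$ with a Muckenhoupt weight $w\in\mathcal A_p$. For $p>1$ they showed that Uspenski\u{\i}'s theorem holds exactly when
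\begin{equation}\label{eq:Rp}
\Rp:=\sum_{i=0}^\infty\left(\frac{2^{ip}}{\mu(B(x,2^i))}\right)^{\frac1{p-1}}<\infty,
\end{equation}
a condition that does not depend on $x$. They also showed that vertical limits may fail under \eqref{eq:Rp}. Later work treats metric spaces, with exceptional curves measured by modulus \cite{KN,KKN}.

Thus the answer depends on the probability measure that one puts on curves, and one may ask for the right measure. Rays and lines cannot be right in general. Almost all of them miss a given set of dimension less than $d-1$, although such a set may have positive $p$-capacity.

For $p=2$ and $w=1$ there is a classical candidate. By theorems of Kakutani \cite{Ka} and Doob \cite{Do62,Do}, Brownian motion started at $x$ hits a compact set with probability equal to the capacitary potential at $x$. It misses exactly the polar sets, and it hits a set immediately exactly when Wiener's integral diverges. When $d\ge3$, functions of finite Dirichlet integral converge along its paths.

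In this paper we construct a random curve with the corresponding properties for every $p\geq2$. Kakutani's identity becomes a two-sided estimate, and the other statements hold unchanged. We also show that no such curve exists for $p<2$.

We know of no earlier result of this kind for $p\ne2$, even when $w=1$. Tug-of-war with noise \cite{PS} represents $p$-harmonic functions as values of a game, but the law of the path depends on the boundary data through the strategies. The $p$-Brownian motion of \cite{BRR} is tied to the parabolic $p$-Laplace equation through its marginals.

The closest precedents concern branching processes. Dynkin \cite{Dy} and Dynkin and Kuznetsov \cite{DK} identified the polar sets of superdiffusions by means of the second order Bessel capacities $C_{2,p}$, $p\ge2$, which belong to semilinear equations. Dhersin and Le Gall \cite{DL} proved a Wiener test for super-Brownian motion; see \cite{Au} for recent work on stable branching random walks. On trees, Lyons \cite{Ly} related percolation to quadratic capacity, and Peres \cite{Pe} transferred this to Brownian paths. Pemantle and Peres \cite{PP} related nonlinear recursions on trees to $p$-capacity. We borrow the stable branching law from the first group of papers and the use of series and parallel laws from the second.

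Some notation is needed to state the results. By a \emph{$p$-PI space} we mean a complete, unbounded geodesic metric space $X$ with a doubling measure $\mu$ that supports a $p$-Poincar\'e inequality. A weight $w$ is \emph{$p$-admissible} if $(\R^d,w\,dx)$ is such a space. This includes all $w\in\mathcal A_p$. Carnot groups and complete noncompact manifolds of nonnegative Ricci curvature are further examples of $p$-PI spaces. Throughout,
\[
\beta=\frac1{p-1}.
\]
With $\capp$ denoting the variational $p$-capacity, we set
\begin{equation}\label{eq:wiener}
\kappa(r)=\frac{\capp(E\cap B(x,r),B(x,2r))}{\capp(B(x,r),B(x,2r))}
\quad\text{and}\quad
W(E,x)=\int_0^\infty\kappa(r)^\beta\,\frac{dr}r .
\end{equation}
The set $E$ is \emph{thin at $x$} if the integral over $(0,1)$ is finite, and \emph{thin at infinity} if the integral over $(1,\infty)$ is finite. Sets of zero capacity are called \emph{polar}. A \emph{random curve from $x$} is a random continuous map $\gamma:[0,\infty)\to X$ with $\gamma(0)=x$. It \emph{hits} $E$ if $\gamma(t)\in E$ for some $t>0$.

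We construct two curves: $\gamma$ in Theorem \ref{thm:wiener} and $\gamma^*$ in Theorem \ref{thm:universal}. Power weights show how they compare with rays.

\begin{remark}
Let $d\ge2$, $p\geq2$ and $w(y)=|y|^\alpha$ with $\alpha>-d$, and start the curves at the origin.
\begin{enumerate}
\item If $\alpha\le p-d$, then $\gamma$ returns to every ball at arbitrarily large times.
\item If $\alpha>p-d$, then every function of finite weighted $p$-energy converges almost surely along $\gamma$ and $\gamma^*$. This includes the range $p-d<\alpha<0$, where vertical limits fail by \cite{EKN}.
\item If $\alpha=0$ and $p>2$, then a subspace of codimension two is missed by almost every ray. It has positive capacity, and $\gamma$ visits it at arbitrarily small and arbitrarily large times.
\item If $\alpha=0$ and $p<d$, then $\gamma$ and almost every ray meet only finitely many of the balls $B(2^ie_d,1)$. The curve $\gamma^*$ meets infinitely many.
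\end{enumerate}
\end{remark}

\subsection{Hitting probabilities}

Let $K\subset\R^d$ be compact. In a large ball, solve $\operatorname{div}(w|\nabla h|^{p-2}\nabla h)=0$ outside $K$, with $h=1$ on $K$ and $h=0$ on the sphere in the Sobolev sense. As the ball grows, these solutions increase to the \emph{capacitary potential} $h_K$.

\begin{theorem}\label{thm:kakutani}
Let $2\le p<\infty$, let $w$ be a $p$-admissible weight on $\R^d$, and let $x\in\R^d$. There is a random curve $\gamma$ from $x$ such that
\[
C^{-1}h_K(x)\le\PP(\gamma\text{ hits }K)\le Ch_K(x)
\]
for every compact set $K\not\ni x$. Here $C$ depends only on $d$, $p$ and the doubling and Poincar\'e constants of $w$.
\end{theorem}

The point is that one curve serves for all $K$, although the equation is nonlinear. We deduce the theorem from the following result.

\begin{theorem}\label{thm:wiener}
Let $2\le p<\infty$, let $X$ be a $p$-PI space and let $x\in X$. There is a random curve $\gamma$ from $x$ such that the following hold for every Borel set $E\subset X$.
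\begin{enumerate}
\item $\PP(\gamma\text{ hits }E)\approx\min\{1,W(E,x)\}$, with constants that depend only on $p$ and the doubling and Poincar\'e constants.
\item The probability that $\gamma$ visits $E$ at arbitrarily small positive times is $0$ if $E$ is thin at $x$, and $1$ otherwise.
\item The probability that $\gamma$ visits $E$ at arbitrarily large times is $0$ if $E$ is thin at infinity, and $1$ otherwise.
\end{enumerate}
\end{theorem}

This gives pathwise descriptions of the basic notions of nonlinear potential theory.

\begin{corollary}\label{cor:dictionary}
The curve of Theorem \ref{thm:wiener} has the following properties.
\begin{enumerate}
\item A Borel set is polar if and only if $\gamma$ almost surely does not hit it.
\item A Borel function $f$ is finely continuous at $x$, in the sense that $\{|f-f(x)|\ge\epsilon\}$ is thin at $x$ for all $\epsilon>0$, if and only if $f(\gamma(t))\to f(x)$ almost surely as $t\to0$.
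\item In weighted $\R^d$, let $\Omega$ be a bounded open set with $x\in\partial\Omega$. Then $x$ is regular for the weighted $p$-Laplace equation if and only if $\inf\{t>0:\gamma(t)\notin\Omega\}=0$ almost surely.
\end{enumerate}
\end{corollary}

\subsection{Limits at infinity}

Let $\Wdp(X)$ be the space of quasicontinuous local Sobolev functions with a $p$-integrable gradient. If $\Rp<\infty$, then the averages of $u\in\Wdp(X)$ over $B(x,r)$ converge as $r\to\infty$ to a number $u_\infty$; see Lemma \ref{lem:averages}. For $\mathcal A_p$-weights this is the radial limit of \cite{EKN}. Our next theorem identifies \eqref{eq:Rp} as a transience criterion.

\begin{theorem}\label{thm:limits}
Let $p$, $X$ and $\gamma$ be as in Theorem \ref{thm:wiener}. For every $u\in\Wdp(X)$, the function $u\circ\gamma$ is almost surely continuous on $(0,\infty)$. Moreover, the following conditions are equivalent:
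\begin{enumerate}
\item $\Rp<\infty$.
\item Almost surely, $\gamma(t)\to\infty$ as $t\to\infty$.
\item For every $u\in\Wdp(X)$ there is a constant to which $u(\gamma(t))$ converges almost surely as $t\to\infty$.
\end{enumerate}
If they hold, the constant is $u_\infty$. If they fail, then $\gamma$ almost surely visits any given non-polar Borel set at arbitrarily large times.
\end{theorem}

A modification of $\gamma$ answers the question about the right measure on curves. When $\Rp<\infty$, call $E$ \emph{negligible} if there is $v\in\Wdp(X)$ with $v\ge1$ on $E$ and $v_\infty=0$. These are the sets on which a Sobolev function can stay away from its limit.

\begin{theorem}\label{thm:universal}
Let $2\le p<\infty$ and let $X$ be a $p$-PI space with $\Rp<\infty$. There is a random curve $\gamma^*$, tending to infinity almost surely, with the following properties.
\begin{enumerate}
\item The probability that $\gamma^*$ visits a Borel set $E$ at arbitrarily large times is $0$ if $E$ is negligible, and $1$ otherwise.
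\item For every $u\in\Wdp(X)$, almost surely $u(\gamma^*(t))\to u_\infty$.
\item Let $\zeta$ be any random curve with property (2). If a Borel function tends to a constant almost surely along $\gamma^*$, then it tends to the same constant almost surely along $\zeta$.
\end{enumerate}
\end{theorem}

For instance, if $w\in\mathcal A_p$, then convergence to a constant along $\gamma^*$ implies convergence along almost every ray, for every Borel function.

\subsection{The range of exponents}

The restriction $p\ge2$ is necessary, even for the qualitative statements and without a weight.

\begin{theorem}\label{thm:sharp}
Consider unweighted $\R^d$ with $d\ge2$, and let $1<p<\infty$. The following conditions are equivalent:
\begin{enumerate}
\item $p\ge2$.
\item There is a random curve that hits a compact set with positive probability if and only if the set is not polar.
\end{enumerate}
If $p<d$, they are also equivalent to the existence of a curve as in Theorem \ref{thm:universal}.
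\end{theorem}

Our curves depend on auxiliary choices, and we claim no Markov property for them. For $2<p<d$ no diffusion can satisfy Theorem \ref{thm:kakutani}; see Example \ref{ex:markov}.

The construction has three steps. First, a branching process on dyadic cubes produces a random set whose hitting probabilities are given exactly by a discrete $p$-capacity. Next, we connect this set into a loop. The difficulty is that connections are needed at all scales and must not increase the hitting probabilities. Here the theorem of Keith and Zhong \cite{KZ} supplies a summable gain. Finally, we join one loop for each scale around $x$. Their intensities are $\beta$-stable, which produces the exponent in \eqref{eq:wiener}.

Section \ref{sec:notation} collects the background. Section \ref{sec:hitting} contains the construction and the proofs of Theorems \ref{thm:kakutani} and \ref{thm:wiener} and Corollary \ref{cor:dictionary}. The counter-examples behind Theorem \ref{thm:sharp} are in Section \ref{sec:examples}. Theorems \ref{thm:limits} and \ref{thm:universal} are proved in Section \ref{sec:limits}.

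\section{Notation and Preliminaries}\label{sec:notation}

\subsection{Metric and measure notions}

Except in Section \ref{sec:examples}, $X$ is a $p$-PI space. Its closed balls are compact. The constants in $\lesssim$ and $\approx$, and the small constants $c_0>0$, depend only on $p$, on the doubling and Poincar\'e constants, and on parameters fixed in the statement at hand. We write $p'=p/(p-1)$ and $u_A=\fint_Au\,d\mu$. A point is \emph{uniform} in $A$ if its law is $\mu|_A/\mu(A)$. The uncentered maximal operator $\M$ is of weak type $(1,1)$ and bounded on $L^t$ for $t>1$. Since $X$ is geodesic and unbounded, $\mu(2B\setminus B)\approx\mu(B)$ for all balls $B$.

Probability spaces are complete. By Choquet's theorem, the event that a random compact set meets a Borel set $E$ is measurable, and its probability is the supremum of the corresponding probabilities for compact subsets of $E$.

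\subsection{Sobolev spaces and capacity}

Our reference for this subsection is \cite[Chapters 4--6]{BB}. The space $\Wdp(X)$ consists of the Newtonian functions $u\in N^{1,p}_{\rm loc}(X)$ whose minimal $p$-weak upper gradient $g_u$ lies in $L^p(X)$. Such a function is quasicontinuous and agrees with a Borel function outside a Borel polar set. On weighted $\R^d$ these are the quasicontinuous Sobolev functions of \cite{HKM}, and $g_u=|\nabla u|$; see \cite[Appendix A.2]{BB}.

By Keith and Zhong \cite{KZ}, $X$ supports a $q$-Poincar\'e inequality for some $q\in(1,p)$, quantitatively. We fix such a $q$. As $X$ is geodesic, for every ball $B$ of radius $r$ and for $t\in\{q,p\}$ we have
\begin{align}
\fint_B|u-u_B|^t\,d\mu&\lesssim r^t\fint_Bg_u^t\,d\mu,\label{eq:PI}\\
\fint_B|u|^t\,d\mu&\lesssim r^t\fint_Bg_u^t\,d\mu\qquad\text{if $u=0$ outside $B$}.\label{eq:friedrichs}
\end{align}

The capacity $\capp(E,\Omega)$ is the infimum of $\int g_u^p\,d\mu$ over $u\in N^{1,p}(X)$ with $u\ge1$ on $E$ and $u=0$ outside $\Omega$. For Borel sets $E\Subset\Omega$ it is the supremum of the capacities of compact subsets. For compact sets, Lipschitz test functions suffice. Let $B$ and $B'$ be balls of comparable radii $r$ and $r'$. Multiplying by a Lipschitz cut-off and using \eqref{eq:PI} and \eqref{eq:friedrichs} gives the standard estimates
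\begin{gather}
\capp(B,2B)\approx\mu(B)r^{-p},\qquad \capp(E,2B)\approx\capp(E,2B')\quad\text{for }E\subset B\cap B',\label{eq:capball}\\
\capp(\{y\in B:|u(y)-u_{2B}|\ge1/2\},2B)\lesssim\int_{2B}g_u^p\,d\mu.\label{eq:weak}
\end{gather}

\subsection{Dyadic cubes}

Let $\delta=1/16$. By \cite[Theorem 2.2]{HyK} there are Borel partitions $\D_k$, $k\in\Z$, of $X$ such that $\D_{k+1}$ refines $\D_k$ and each $Q\in\D_k$ satisfies
\[
B(x_Q,\ell(Q)/3)\subset Q\subset B(x_Q,2\ell(Q)),\qquad\ell(Q):=\delta^k.
\]
Cubes of different generations are regarded as distinct. We put $\D_{>k}=\bigcup_{j>k}\D_j$ and
\begin{gather*}
c(Q)=\mu(Q)\ell(Q)^{-p},\qquad B_Q=B(x_Q,4\ell(Q)),\qquad B_Q^*=B(x_Q,41\ell(Q)),\\
\capp_Q(E)=\capp(E\cap B_Q^*,2B_Q^*).
\end{gather*}

A \emph{successor} of $R\in\D_k$ is a cube $Q\in\D_{k+1}$ contained in $B_R$. Every cube of $\D_{k+1}$ that meets $B(x_R,3\ell(R))$ is a successor of $R$. By doubling, a cube has boundedly many successors and is a successor of boundedly many cubes, and $c(Q)\approx c(R)$ for each such pair.

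Let $\mathcal T(R)$ consist of the successors of $R$ and all their descendants. For $Q\in\mathcal T(R)$ we put $\hat Q=R$ if $Q$ is a successor of $R$. Otherwise $\hat Q$ is the parent of $Q$.

\section{Hitting Probabilities}\label{sec:hitting}

In this section $p\ge2$, so that $0<\beta\le1$.

\subsection{A discrete capacity}

Fix $k\in\Z$. For $\phi:\D_{>k}\to[0,\infty)$, let $I\phi(Q)$ be the sum of $\phi$ over $Q$ and its ancestors in $\D_{>k}$. For a finite family $\F\subset\D_{>k}$ define
\[
\En(\phi)=\sum_Qc(Q)\phi(Q)^p,\qquad C_k(\F)=\min\{\En(\phi):I\phi\ge1\text{ on }\F\}.
\]
The minimizer is supported on the cubes of $\F$ and their ancestors. For a compact set $K$, let $\F_n(K)$ be the family of cubes of $\D_n$ that meet $K$. The numbers $C_k(\F_n(K))$ decrease in $n$, and we denote their limit by $C_k(K)$.

We first compare $C_k$ with the variational capacity. Comparisons of this type go back to Hedberg and Wolff \cite{HW}; see also \cite{ARSW}. The next lemma is a form of Wolff's inequality, compare \cite{COV}. We include the short proof.

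\begin{lemma}\label{lem:wolff}
Let $\nu\ge0$ be a finitely supported function on $\D_{>k}$ such that the sum of $\nu$ over the children of any $Q$ is at most $\nu(Q)$. Put $a(Q)=\ell(Q)\nu(Q)/\mu(Q)$. If $0<s\le1<t<\infty$, then
\[
\int\Big(\sum_Qa(Q)^s1_Q\Big)^t\,d\mu\lesssim\sum_Qa(Q)^{st}\mu(Q).
\]
\end{lemma}

\begin{proof}
Let $b=a^s$ and $b^*=\sup_Qb(Q)1_Q$. Summing over the descendants $P$ that are $j$ generations below $Q$, H\"older's inequality gives
\[
\sum_Pb(P)\mu(P)=(\delta^j\ell(Q))^s\sum_P\nu(P)^s\mu(P)^{1-s}\le\delta^{js}b(Q)\mu(Q).
\]
So the sum over $Q$ and all its descendants is $\lesssim b(Q)\mu(Q)\le\int_Qb^*\,d\mu$. Let $0\le h\in L^{t'}$, where $t'=t/(t-1)$. Applying this bound to the maximal cubes with $h_Q>\lambda$, we get
\begin{align*}
\sum_Qb(Q)\int_Qh\,d\mu&=\int_0^\infty\sum_{h_Q>\lambda}b(Q)\mu(Q)\,d\lambda\\
&\lesssim\int_0^\infty\int_{\{\M h>\lambda\}}b^*\,d\mu\,d\lambda\lesssim\|b^*\|_t\|h\|_{t'}.
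\end{align*}
Since $\|b^*\|_t^t\le\sum_Qb(Q)^t\mu(Q)$, duality completes the proof.
\end{proof}

\begin{lemma}\label{lem:compare}
If $R\in\D_k$ and $K\subset B_R^*$ is compact, then $C_k(K)\approx\capp_R(K)$.
\end{lemma}

\begin{proof}
Let $\phi$ be the minimizer for $\F_n(K)$ and put $\nu(Q)=c(Q)\phi(Q)^{p-1}$. We may add a small amount to $\phi(Q)$ and subtract it from each child of $Q$ on which $\phi>0$, without violating the constraint. The first variation shows that $\nu$ satisfies the assumption of Lemma \ref{lem:wolff}. Note that
\[
a(Q)^\beta=\phi(Q)/\ell(Q)\qquad\text{and}\qquad\sum_Qa(Q)^{p'}\mu(Q)=\En(\phi).
\]

The Lipschitz function $u=\sum_Q\phi(Q)(1-\dist(\cdot,Q)/\ell(Q))_+$ is at least $1$ on $K$ and vanishes outside $2B_R^*$. Also $g_u\le\sum_Qa(Q)^\beta1_{B_Q}$. Since $\int_{B_Q}h\,d\mu\lesssim\int_Q\M h\,d\mu$ for $h\ge0$, duality and Lemma \ref{lem:wolff} with $(s,t)=(\beta,p)$ give
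\[
\|g_u\|_p^p\lesssim\Big\|\sum_Qa(Q)^\beta1_Q\Big\|_p^p\lesssim\En(\phi).
\]
Letting $n\to\infty$, we obtain $\capp_R(K)\lesssim C_k(K)$.

Conversely, let $u$ be Lipschitz, at least $1$ on $K$ and zero outside $2B_R^*$. Put $f=(\M g_u^q)^{1/q}$, so that $\|f\|_p\lesssim\|g_u\|_p$. For $y\in K$, let $Q_j\in\D_j$ contain $y$ and let $u_j=u_{B(y,\delta^j)}$. By \eqref{eq:friedrichs} and \eqref{eq:PI},
\[
|u_{k+1}|\lesssim\ell(Q_{k+1})\inf_{Q_{k+1}}f,\qquad|u_{j+1}-u_j|\lesssim\ell(Q_j)\inf_{Q_j}f .
\]
For large $n$ we have $u_n\ge1/2$ for all $y\in K$. Define $\psi(Q)=C\ell(Q)f_Q$ on the cubes of $\F_n(K)$ and their ancestors, and $\psi=0$ elsewhere. For a suitable $C$ we have $I\psi\ge1$ on $\F_n(K)$. The derivative of $\En(\phi+t(\psi-\phi))$ at $t=0$ is therefore nonnegative. Together with Lemma \ref{lem:wolff} for $(s,t)=(1,p')$, this yields
\[
\En(\phi)\le\sum_Q\nu(Q)\psi(Q)=C\int f\sum_Qa(Q)1_Q\,d\mu\lesssim\|g_u\|_p\,\En(\phi)^{1/p'}.
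\]
Thus $C_k(K)\le\En(\phi)\lesssim\|g_u\|_p^p$.
\end{proof}

\subsection{A branching process}

The function $\Phi(s)=s(1+s^\beta)^{-1/\beta}$ increases from $0$ to $1$ on $[0,\infty)$, and $\Phi'(s)=(1+s^\beta)^{-p}$. Since $\beta\le1$, this derivative is completely monotone. By Bernstein's theorem there is a random variable $Y>0$ with $\EE e^{-sY}=1-\Phi(s)$.

Given $R\in\D_k$ and $z\ge0$, the \emph{cascade at $R$ with intensity $z$} is the following family of random variables $Z_Q$, $Q\in\mathcal T(R)$. Put $Z_R=z$. Given the previous generations, the variables of the next generation are independent, and
\[
Z_Q=c(Q)^{-1}(Y_1+\dots+Y_N).
\]
Here $N$ is Poisson with mean $c(Q)Z_{\hat Q}$, and the $Y_i$ are independent copies of $Y$. Thus
\begin{equation}\label{eq:laplace}
\begin{split}
\EE(e^{-sZ_Q}\mid Z_{\hat Q})&=\exp\big(-Z_{\hat Q}\,(s^{-\beta}+c(Q)^{-\beta})^{-1/\beta}\big),\\
\PP(Z_Q=0\mid Z_{\hat Q})&=\exp(-Z_{\hat Q}\,c(Q)).
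\end{split}
\end{equation}
This is the transition law of the stable continuous-state branching process of index $p'$. We call $Q$ \emph{alive} if $Z_Q>0$. If $Q$ is alive, so are its ancestors in $\mathcal T(R)$.

\begin{lemma}\label{lem:cascade}
If $\F\subset\mathcal T(R)$ is finite, then
\[
\PP(\text{some cube of $\F$ is alive})=1-\exp(-zC_k(\F)).
\]
For any $\F\subset\mathcal T(R)$, this probability is at most $z\En(\phi)$ whenever $I\phi\ge1$ on $\F$. In particular, $Q$ is alive with probability at most $zc(Q)$.
\end{lemma}

\begin{proof}
Neither side of the identity changes if we keep only the maximal cubes of $\F$, so we do that. Put $s(Q)=c(Q)$ for $Q\in\F$, and define $s$ on the ancestors of these cubes by
\[
s(Q)=\Big(\Big(\sum_{\hat P=Q}s(P)\Big)^{-\beta}+c(Q)^{-\beta}\Big)^{-1/\beta}.
\]
On all other cubes $s=0$. Let $Q$ be in $\F$ or an ancestor of a cube of $\F$. By \eqref{eq:laplace} and induction towards the root, the conditional probability given $Z_{\hat Q}$ that no cube of $\F$ equal to or descending from $Q$ is alive equals $\exp(-Z_{\hat Q}s(Q))$. On the other hand,
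\begin{equation}\label{eq:series}
\min_{0\le t\le1}\big(ct^p+s(1-t)^p\big)=(s^{-\beta}+c^{-\beta})^{-1/\beta}.
\end{equation}
The same induction therefore shows that $s(Q)$ is the least energy of a function supported on $Q$ and its descendants with $I\phi\ge1$ on those cubes of $\F$. Summing over the successors of $R$ proves the identity. The second claim follows by exhausting $\F$ with finite families.
\end{proof}

\subsection{Links}

We now construct the curves that connect the cubes. The first step is a pencil of curves in the spirit of Semmes. The use of the minimax theorem for this purpose comes from \cite{DEKS}.

\begin{lemma}\label{lem:pencil}
For every ball $B$ of radius $r$ there is a random rectifiable curve $\sigma$ in $\overline{10B}$, whose endpoints are independent and uniform in $B$, such that for all open sets $U$
\[
\EE\int_\sigma1_U\,ds\lesssim r\left(\frac{\mu(U)}{\mu(B)}\right)^{1/q}.
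\]
\end{lemma}

\begin{proof}
For a positive continuous function $\rho$ on $\overline{10B}$ put $\|\rho\|=(\fint_{10B}\rho^q\,d\mu)^{1/q}$. Let $d_\rho(a,b)$ be the minimum of $\int_\sigma\rho\,ds$ over curves from $a$ to $b$ in $\overline{10B}$. For $a\in B$, the function $v=d_\rho(a,\cdot)$ is Lipschitz on $3B$ with upper gradient $\rho$. Applying \eqref{eq:PI} on the balls $B(y,2^{1-j}r)$, $j\ge0$, gives
\[
|v(y)-v_B|\lesssim r\,\M(\rho^q1_{10B})(y)^{1/q},\qquad y\in B.
\]
We use this for $y=a$ and $y=b$. Since $q>1$, the weak type inequality yields
\begin{equation}\label{eq:drho}
\fint_B\fint_Bd_\rho(a,b)\,d\mu(a)\,d\mu(b)\le C_1r\|\rho\|.
\end{equation}

Let $\Pi$ be the set of laws of curves $[0,1]\to\overline{10B}$ with independent uniform endpoints in $B$ and with expected Lipschitz constant at most $2C_1r$. This set is convex. It is weakly compact by the theorems of Arzel\`a--Ascoli and Prokhorov. The function
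\[
F(\pi,\rho)=\EE_\pi\int_\sigma\rho\,ds-2C_1r\|\rho\|
\]
is affine and lower semicontinuous in $\pi\in\Pi$, and concave and continuous in $\rho$.

Given $\rho$, choose measurably for each pair of endpoints a minimizer for $d_{\rho+\|\rho\|}$, parametrized with constant speed. By \eqref{eq:drho}, its law $\pi$ satisfies $\EE_\pi\int_\sigma(\rho+\|\rho\|)\,ds\le2C_1r\|\rho\|$. Hence $\pi\in\Pi$ and $F(\pi,\rho)\le0$. By Sion's minimax theorem \cite{Si}, there is one $\pi\in\Pi$ with $F(\pi,\rho)\le0$ for all $\rho$. The inequality extends to continuous $\rho\ge0$, and we let $\rho$ increase to $1_U$.
\end{proof}

A pencil may pass through some small cubes too often. We discard the curves that do so, and choose endpoints for which enough curves remain. Put $\varepsilon=(p-q)/2$.

\begin{lemma}\label{lem:links}
There are random points $\xi_Q\in Q$, one for each cube, and random curves $\sigma_{R,Q}$, one for each cube $R$ and each successor $Q$ of $R$, with the following properties. The curve $\sigma_{R,Q}$ joins $\xi_R$ to $\xi_Q$ in $\overline{10B_R}$. If $R\in\D_k$ and $P\in\D_{k+j}$ with $j\ge1$, then
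\begin{equation}\label{eq:link}
\PP(\sigma_{R,Q}\text{ meets }P)\lesssim\delta^{\varepsilon j}\frac{c(P)}{c(R)}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $R\in\D_k$ and let $\sigma$ be given by Lemma \ref{lem:pencil} for $B_R$. For a large constant $\Lambda$, call $P\in\D_{k+j}$, $j\geq1$, \emph{heavy} if
\[
\PP(\sigma\text{ meets }\overline P)>\Lambda\delta^{\varepsilon j}\frac{c(P)}{c(R)}=\Lambda\delta^{-(q+\varepsilon)j}\frac{\mu(P)}{\mu(R)}.
\]
Let $T_j$ and $\theta_j$ be the sums of $\PP(\sigma\text{ meets }\overline P)$ and of $\mu(P)/\mu(R)$, respectively, over the heavy cubes of $\D_{k+j}$. These cubes lie in $11B_R$, so $T_j<\infty$ and $\theta_j\lesssim1$. By definition, $\theta_j\le\Lambda^{-1}\delta^{(q+\varepsilon)j}T_j$.

A curve that meets $\overline P$ either starts in $B_P$ or has length at least $\ell(P)$ in $B_P$. The balls $B_P$ of one generation have bounded overlap, so Lemma \ref{lem:pencil} gives
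\[
T_j\lesssim\theta_j+\delta^{-j}\theta_j^{1/q}\lesssim\delta^{-j}\theta_j^{1/q}.
\]
Combining the two bounds, we get $T_j^{q-1}\lesssim\Lambda^{-1}\delta^{\varepsilon j}$. Call a curve \emph{clean} if it meets the closure of no heavy cube. Given $\eta>0$, we can thus choose $\Lambda$, independently of $R$, so that $\sigma$ is clean with probability at least $1-\eta/4$.

Let $\pi_{a,y}$ be the conditional law of $\sigma$ given its endpoints $(a,y)$, and let
\[
G_R=\Big\{a\in B_R:\fint_{B_R}\pi_{a,y}(\text{not clean})\,d\mu(y)\le\tfrac14\Big\}.
\]
Then $\mu(B_R\setminus G_R)\le\eta\mu(B_R)$. For $a,b\in G_R$, choose $y$ uniformly in $B_R$, and then two curves with laws $\pi_{a,y}$ and $\pi_{b,y}$. Condition on the event that both are clean, which has probability at least $1/2$. The first curve followed by the reverse of the second joins $a$ to $b$. It meets $P$ with probability at most $2m(a)+2m(b)$, where
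\[
m(a)=\fint_{B_R}\pi_{a,y}(\text{clean and meets }\overline P)\,d\mu(y).
\]
If $P$ is heavy, then $m=0$. So in all cases $m_{B_R}\le\Lambda\delta^{\varepsilon j}c(P)/c(R)$.

For each cube $Q$, intersect $Q\cap G_Q$ with the sets $G_R$ for the boundedly many $R$ of which $Q$ is a successor. We fix $\eta$ so small that the intersection has measure at least $\mu(Q)/2$, and choose $\xi_Q$ uniformly in it. Given these points, let $\sigma_{R,Q}$ be the above curve with $a=\xi_R$ and $b=\xi_Q$. Then $\EE m(\xi_R)+\EE m(\xi_Q)\lesssim m_{B_R}$, which proves \eqref{eq:link}.
\end{proof}

We call the curves $\sigma_{R,Q}$ \emph{links} and fix one such system. All cascades below are independent of it.

\subsection{Loops}

Take a cascade at $R\in\D_k$ with intensity $z$, and write $\sigma_Q=\sigma_{\hat Q,Q}$ for $Q\in\mathcal T(R)$. Begin with the constant loop at $\xi_R$. Replace it by the loop which, for each living successor $Q$ in turn, runs along $\sigma_Q$, rests at $\xi_Q$ for a time interval and runs back. Then modify each resting interval in the same way, using the living children of $Q$, and continue.

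The step that adds generation $n$ moves the loop by $\lesssim\delta^n$. Hence the loops converge uniformly to a random loop $\Gamma_{R,z}$ based at $\xi_R$. Its image is the closure of the union of $\{\xi_R\}$ and the links $\sigma_Q$ of the living cubes. It lies in $B_R^*$.

\begin{proposition}\label{prop:loop}
Let $R\in\D_k$, let $z\ge0$ and let $E$ be a Borel set.
\begin{enumerate}
\item Every link $\sigma_{R,Q}$ meets $E$ with probability $\lesssim\capp_R(E)/c(R)$.
\item The loop $\Gamma_{R,z}$ meets $E$ with probability $\lesssim(z+c(R)^{-1})\capp_R(E)$.
\item If $E\subset B(x_R,3\ell(R))$, then $\Gamma_{R,z}$ meets $E$ on an event that is determined by the set of living cubes and has probability at least $1-\exp(-c_0z\capp_R(E))$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (3), choose a compact set $K\subset E$ with $\capp_R(K)\ge\capp_R(E)/2$. Then $\F_n(K)\subset\mathcal T(R)$ for $n>k$. The events that some cube of $\F_n(K)$ is alive decrease in $n$. By Lemma \ref{lem:cascade}, their intersection has probability $1-\exp(-zC_k(K))$. On this intersection the loop passes through points $\xi_Q$ arbitrarily close to $K$, and so it meets $K$. Lemma \ref{lem:compare} now gives (3).

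For (1) and (2) we may assume that $E$ is a compact subset of $B_R^*$. Let $\phi$ be the minimizer for $\F_n(E)$. It vanishes beyond generation $n$, and
\begin{equation}\label{eq:cover}
\sum_{P\in\D_{>k},\,P\ni y}\phi(P)\ge1\qquad\text{for all }y\in E.
\end{equation}
By Lemma \ref{lem:compare}, it suffices to prove both bounds with $\En(\phi)$ in place of $\capp_R(E)$, and then let $n\to\infty$. Put $\lambda_j=b\,\delta^{\varepsilon j/(2p)}$, with $b$ chosen so that $\sum_{j\ge1}\lambda_j=1/2$.

If $\sigma_{R,Q}$ meets $E$, then by \eqref{eq:cover} it meets a cube $P\in\D_{k+j}$, $j\ge1$, with $\phi(P)\ge\lambda_j$. By \eqref{eq:link}, the probability of this is
\[
\lesssim\sum_{j\ge1}\sum_{P\in\D_{k+j}}\delta^{\varepsilon j}\frac{c(P)}{c(R)}\frac{\phi(P)^p}{\lambda_j^p}\lesssim\frac{\En(\phi)}{c(R)}.
\]
This proves (1). It also bounds the probability that $\xi_R\in E$.

We turn to (2). For $Q\in\mathcal T(R)$, the closed ball $U_Q=\overline B(x_Q,704\,\ell(Q))$ contains $\sigma_Q$ and the links of all descendants of $Q$. Let $\tilde\phi(Q)$ be the sum of $\phi(P)$ over the cubes $P$ of the same generation as $Q$ that meet $U_Q$, and let $\tilde\phi=0$ off $\mathcal T(R)$. By doubling, $\En(\tilde\phi)\lesssim\En(\phi)$. Put
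\[
\mathcal G=\{Q\in\mathcal T(R):I\tilde\phi(Q)\ge1/2\}.
\]
By Lemma \ref{lem:cascade}, some cube of $\mathcal G$ is alive with probability $\lesssim z\En(\phi)$.

Suppose that no cube of $\mathcal G$ is alive and that the loop contains a point $y\in E\setminus\{\xi_R\}$. Each generation of $\mathcal T(R)$ is finite, so there is a living cube $Q$ of one of two kinds. Either $Q$ has generation less than $n$ and $y\in\sigma_Q$, or $Q\in\D_n$ and $y$ lies in the closure of the union of the links of $Q$ and its descendants. In both cases $y\in U_{Q'}$ for $Q'=Q$ and for every ancestor $Q'$ of $Q$ in $\mathcal T(R)$. Hence
\[
\sum_{P\ni y,\ \ell(P)\ge\ell(Q)}\phi(P)\le I\tilde\phi(Q)<\tfrac12 .
\]
By \eqref{eq:cover}, the smaller cubes that contain $y$ contribute more than $1/2$. So $Q$ is of the first kind, and $\sigma_Q$ meets a cube $P$ with $\ell(P)=\delta^j\ell(Q)$, $j\ge1$, and $\phi(P)\ge\lambda_j$.

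Fix such a pair $(Q,P)$. By independence, Lemma \ref{lem:cascade} and \eqref{eq:link},
\[
\PP(Q\text{ is alive and }\sigma_Q\text{ meets }P)\lesssim zc(Q)\,\delta^{\varepsilon j}\frac{c(P)}{c(Q)}=z\delta^{\varepsilon j}c(P).
\]
For given $P$ and $j$, only boundedly many $Q$ have $U_Q\cap P\ne\emptyset$. The sum over all pairs is therefore
\[
\lesssim z\sum_{j\ge1}\sum_P\delta^{\varepsilon j}c(P)\frac{\phi(P)^p}{\lambda_j^p}\lesssim z\En(\phi)\sum_{j\ge1}\delta^{\varepsilon j/2}\lesssim z\En(\phi).
\]
Adding the three contributions proves (2).
\end{proof}

\subsection{The curve}

Fix $x\in X$, and let $R_k\in\D_k$ be the cube that contains $x$. Let $S_k$, $k\in\Z$, be independent positive random variables with
\begin{equation}\label{eq:stable}
\EE e^{-sS_k}=e^{-s^\beta},\qquad s\ge0.
\end{equation}
They are one-sided stable if $p>2$, and equal to $1$ if $p=2$. Given these variables, take independent cascades at the cubes $R_k$, with intensities $z_k=S_k/c(R_k)$.

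During the time interval $[2^{-k},2^{1-k}]$, the curve $\gamma$ runs through $\Gamma_{R_k,z_k}$ and then backwards along $\sigma_{R_{k-1},R_k}$. This piece, which we call $\gamma_k$, leads from $\xi_{R_k}$ to $\xi_{R_{k-1}}$. It lies in
\[
B_{R_k}^*\cup B^*_{R_{k-1}}\subset B(x,\delta^{k-3}).
\]
So, with $\gamma(0)=x$, we obtain a random curve from $x$.

\begin{proof}[Proof of Theorem \ref{thm:wiener}]
Let $E$ be a Borel set and put $\kappa_k=\kappa(\delta^k)$. We have $\kappa\le1$, and \eqref{eq:capball} gives $\kappa(r)\lesssim\kappa(r')$ for $r\le r'\le16r$. Thus $W(E,x)\approx\sum_{k\in\Z}\kappa_k^\beta$. Likewise, $E$ is thin at $x$ if and only if $\sum_{k\ge0}\kappa_k^\beta<\infty$, and thin at infinity if and only if $\sum_{k\le0}\kappa_k^\beta<\infty$.

We apply parts (1) and (2) of Proposition \ref{prop:loop} conditionally on $S_k$. Using \eqref{eq:capball}, the inequality $\min\{1,t\}\le2(1-e^{-t})$ and \eqref{eq:stable}, we get
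\begin{equation}\label{eq:upper}
\PP(\gamma_k\text{ meets }E)\lesssim\kappa_{k-3}+\EE\min\{1,S_k\kappa_{k-3}\}\lesssim\kappa_{k-3}^\beta .
\end{equation}
Next, apply part (3) to $E\cap B(x,\delta^k)$. It gives an event $H_k$, determined by the $k$th cascade, on which $\gamma_k$ meets $E$. These events are independent, and
\begin{equation}\label{eq:lower}
1-\PP(H_k)\le\EE\exp(-c_0S_k\kappa_k)=\exp(-c_0^\beta\kappa_k^\beta).
\end{equation}
It follows that
\[
1-\exp\Big(-c_0^\beta\sum_k\kappa_k^\beta\Big)\le\PP(\gamma\text{ hits }E)\lesssim\sum_k\kappa_k^\beta,
\]
which is (1). Claims (2) and (3) follow from \eqref{eq:upper}, \eqref{eq:lower} and the two Borel--Cantelli lemmas, applied as $k\to\infty$ and as $k\to-\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dictionary}]
A set is polar if and only if $W(E,x)=0$, which gives (1). For (2), apply Theorem \ref{thm:wiener}(2) to the sets $\{|f-f(x)|\ge1/n\}$. By the Wiener criterion \cite{KM,Mi}, the point $x$ is regular if and only if $\R^d\setminus\Omega$ is not thin at $x$. This gives (3).
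\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kakutani}]
It remains to check that $h_K(x)\approx\min\{1,W(K,x)\}$, which follows from two known estimates. Let $K\subset B(x,r)$, and let $h$ be the capacitary potential of $K$ in $\Omega=B(x,8r)$. Maz'ya's estimate \cite[Lemma 6.25]{HKM} states that
\[
1-h(x)\le\exp\Big(-c_0\int_0^r\kappa(t)^\beta\,\frac{dt}t\Big).
\]
Letting $r\to\infty$ gives the lower bound for $h_K(x)$.

Let $\nu=-\operatorname{div}(w|\nabla h|^{p-2}\nabla h)$, a measure supported on $K$. The estimate of Kilpel\"ainen and Mal\'y \cite{KM}, in Mikkonen's weighted form \cite{Mi}, reads
\begin{equation}\label{eq:KM}
h(x)\lesssim m+\int_0^{2r}\left(\frac{t^p\nu(B(x,t))}{\mu(B(x,t))}\right)^\beta\frac{dt}t,\qquad m=\inf_{B(x,r)}h.
\end{equation}
Testing the equation with $\min\{h,m\}$ gives $m^p\capp(B(x,r),\Omega)\le m\nu(K)$. So $m$ is bounded by a constant times the part of the integral over $(r,2r)$.

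Now test with $\varphi^p(h+\eta)^{1-p}$, where $0\le\varphi\in C_c^\infty(\Omega)$ and $\eta>0$. Young's inequality and $h\le1$ give
\[
(1+\eta)^{1-p}\int\varphi^p\,d\nu\le\int|\nabla\varphi|^p\,d\mu .
\]
Hence $\nu(F)\le\capp(F,\Omega)$ for compact $F\subset K$. Consequently
\[
\nu(B(x,t))\le\capp(K\cap B(x,t),B(x,2t))\qquad\text{for }t\le2r.
\]
Thus \eqref{eq:KM} yields $h(x)\lesssim W(K,x)$. Since also $h\le1$, letting $r\to\infty$ gives the upper bound.
\end{proof}

\section{Counter-examples}\label{sec:examples}

In this section we work in unweighted $\R^d$, $d\ge2$. For $p<2$ we produce two random sets, one polar and the other not, such that any closed set which can meet the second can also meet the first.

\begin{lemma}\label{lem:twosets}
Let $1<p<2$. There are random compact sets $K,K'\subset[0,1]^d$ such that
\begin{enumerate}
\item $K'$ is almost surely polar;
\item $K$ is non-polar with positive probability;
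\item if $S$ is closed and $\PP(K\cap S\ne\emptyset)>0$, then $\PP(K'\cap S\ne\emptyset)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau=\min\{p,d-p\}/2$. Let $a=(a_n)$ be a sequence with $a_0=1$ and $2^{-\tau}\le a_{n+1}/a_n\le2^\tau$, and put $\pi_n=2^{-pn}/a_n$. Consider the usual closed dyadic subcubes of $[0,1]^d$, and write $|Q|=n$ if $Q$ has side $2^{-n}$. Retain each cube with $|Q|=n\geq1$ independently with probability $\pi_n/\pi_{n-1}$. These probabilities lie between $2^{-p-\tau}>2^{-d}$ and $2^{-p+\tau}<1$. A cube \emph{survives} if it and all its ancestors are retained. Let $K(a)$ be the set of points that lie in a surviving cube of every generation.

A closed set $S$ meets $K(a)$ if and only if the tree of cubes that meet $S$ has an infinite surviving branch. By Lyons' theorem \cite{Ly}, this has positive probability if and only if that tree carries a nonzero flow $\theta$ of finite energy for the resistances $\pi_n^{-1}-\pi_{n-1}^{-1}\approx\pi_n^{-1}$. The energy condition reads
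\begin{equation}\label{eq:flow}
\sum_n a_n2^{pn}\sum_{|Q|=n}\theta(Q)^2<\infty.
\end{equation}

Let $a_n=N/(n+N)$, with $N$ so large that the ratio condition holds, and put $K=K(a)$. Choose integers $n_j$ uniformly at random in $[2^j,2^{j+1})$, $j\ge0$, and set
\[
a_n'=\max\Big\{a_n,\ \sup_j2^{-\tau|n-n_j|}\Big\},\qquad K'=K(a').
\]
The sequence $a'$ also satisfies the ratio condition, and
\[
\EE a_n'\le a_n+\sum_{m\ge1}\frac2m2^{-\tau|n-m|}\lesssim a_n .
\]
So a flow that satisfies \eqref{eq:flow} for $a$ almost surely satisfies it for $a'$. This proves (3).

We have $a'_{n_j}=1$. Given $a'$, the expected number of surviving cubes of generation $n_j$ is therefore $2^{(d-p)n_j}$. By Fatou's lemma, $\mathcal H^{d-p}(K')<\infty$ almost surely. Such sets are polar \cite[Section 4.7]{EG}, which proves (1).

For (2), condition on the survival of a cube $Q$ in the construction of $K$. Let $N_m$ be the number of its surviving descendants $m$ generations later. Then $M_m=N_m/\EE N_m$ is a martingale with mean one. Its increments are normalized sums of $N_m$ conditionally independent, bounded and centered variables. The Marcinkiewicz--Zygmund inequality gives
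\[
\|M_{m+1}-M_m\|_{p'}\lesssim(\EE N_m)^{-1/2}\|M_m\|_{p'}^{1/2}\le2^{-(d-p-\tau)m/2}\|M_m\|_{p'}.
\]
Hence $M_m$ is bounded in $L^{p'}$, uniformly in $Q$, and converges to a limit $M_Q$ with mean one.

Put $\nu(Q)=M_Q/(2^{dn}\pi_n)$ if $|Q|=n$ and $Q$ survives, and $\nu(Q)=0$ otherwise. This is a flow, and it is nonzero with positive probability. Since $\beta>1$,
\[
\EE\sum_n2^{(d-p)\beta n}\sum_{|Q|=n}\nu(Q)^{p'}\lesssim\sum_n2^{(d-p)\beta n}(2^{dn}\pi_n)^{-\beta}=\sum_na_n^\beta<\infty.
\]
The flow induces a measure $\bar\nu$ on $K$. A ball of radius $2^{-n}$ meets boundedly many cubes of generation $n$, so almost surely
\[
\int\int_0^1\big(t^{p-d}\bar\nu(B(y,t))\big)^\beta\,\frac{dt}t\,d\bar\nu(y)<\infty.
\]
By Wolff's inequality \cite{HW}, $\bar\nu$ then belongs to the dual of $W^{1,p}(\R^d)$. So $K$ is not polar when $\bar\nu\ne0$.
\end{proof}

\begin{example}\label{ex:polar}
Let $1<p<2$.
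\begin{enumerate}
\item Let $S$ be a countable union of random closed sets. If $S$ almost surely misses each compact polar set, then it almost surely misses some compact non-polar set.
\item Let $S$ be a random closed set such that $S\cap E$ is almost surely bounded for each polar Borel set $E$. Then $S\cap E$ is almost surely bounded for some closed set $E$ that is not negligible.
\end{enumerate}
\end{example}

\begin{proof}
Take the sets of Lemma \ref{lem:twosets} independent of $S$. In (1), Fubini's theorem shows that almost every realization of $S$ almost surely misses $K'$. By part (3) of the lemma, it almost surely misses $K$. By Fubini's theorem again, almost every realization of $K$ is almost surely missed by $S$, and some of these realizations are non-polar.

For (2), let $E'$ be the union, over $m\in\Z^d$, of an infinite sequence of independent copies of $m+K'$. It is almost surely polar. So for almost every realization of $S$, the set $S\cap E'$ is almost surely bounded. If this realization meets $m+K'$ with positive probability, then it almost surely meets one of the copies. This can therefore happen for only finitely many $m$.

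Let $E=\bigcup_m(m+K_m)$, where the $K_m$ are independent copies of $K$. By part (3) of the lemma and Fubini's theorem, for almost every realization of $E$ the set $S\cap E$ is almost surely bounded. Let $B=B(0,2\sqrt d)$. Almost surely, $\capp(K_m,2B)$ does not tend to zero as $|m|\to\infty$. Such a set $E$ is not negligible. Indeed, if $v\ge1$ on $E$ and $v_\infty=0$, then $v\in L^{dp/(d-p)}$ by the Sobolev inequality. So $v_{m+2B}\to0$, and \eqref{eq:weak} forces $\capp(K_m,2B)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For $p\ge2$ the curves are given by Corollary \ref{cor:dictionary} and, when $p<d$, by Theorem \ref{thm:universal}, which is proved in the next section. Let $p<2$. Example \ref{ex:polar}(1), applied to $S=\bigcup_n\gamma([1/n,n])$, shows that (2) fails. A curve that tends to infinity has a closed image $S$, and it visits $E$ at arbitrarily large times if and only if $S\cap E$ is unbounded. Polar sets are negligible. So Example \ref{ex:polar}(2) rules out property (1) of Theorem \ref{thm:universal}.
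\end{proof}

The last example explains why the Markov property has to be given up.

\begin{example}\label{ex:markov}
If $2<p<d$, then no strong Markov process on $\R^d$ with continuous paths satisfies $\PP_y(\text{hit }K)\approx h_K(y)$ for all compact sets $K$ and all $y\notin K$.
\end{example}

\begin{proof}
Fix distinct unit vectors $y_1,\dots,y_N$. Let $K_i=\overline B(y_i,\rho)$ and $t=\rho^{(d-p)\beta}$ with $\rho$ small, so that $h_{K_i}(y)=t|y-y_i|^{-(d-p)\beta}$ outside $K_i$. Started at the origin, such a process would hit each $K_i$ with probability $\approx t$. By the strong Markov property, it would hit two given balls with probability $O(t^2)$ as $\rho\to0$. So for small $\rho$ it would hit $K=\bigcup_iK_i$ with probability $\gtrsim Nt$. But subadditivity of capacity gives $h_K(0)\lesssim W(K,0)\lesssim N^\beta t$. As $\beta<1$, this is a contradiction for large $N$.
\end{proof}

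\section{Limits at Infinity}\label{sec:limits}

We return to a $p$-PI space with $p\ge2$, and to the notation of Section \ref{sec:hitting}. By doubling, $\Rp\approx\sum_{k\le0}c(R_k)^{-\beta}$.

\subsection{Transience and recurrence}

The first part of the next lemma is known; compare \cite{EKN,KN}.

\begin{lemma}\label{lem:averages}
Let $\Rp<\infty$ and $u\in\Wdp(X)$.
\begin{enumerate}
\item There is a number $u_\infty$ such that $\fint_{B_j}|u-u_\infty|\,d\mu\to0$ whenever $B_j$ are balls with radii $r_j\to\infty$ and $\sup_j\dist(x,B_j)/r_j<\infty$. In particular, the sets $\{|u-u_\infty|\ge\epsilon\}$, $\epsilon>0$, are negligible.
\item Every negligible set is thin at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f=(\M g_u^q)^{1/q}\in L^p$, and put $D_i=B(x,2^i)$ and $A_i=D_{i+1}\setminus D_i$. By \eqref{eq:PI},
\[
|u_{D_{i+1}}-u_{D_i}|\lesssim2^i\inf_{A_i}f\lesssim2^i\mu(D_i)^{-1/p}\|f\|_{L^p(A_i)}.
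\]
By H\"older's inequality, the sum over $i\ge0$ is $\lesssim\Rp^{1/p'}\|f\|_p$. So $u_{D_i}$ has a limit $u_\infty$. Since $2^{ip}/\mu(D_i)\to0$, \eqref{eq:PI} gives $\fint_{D_i}|u-u_\infty|\,d\mu\to0$. Each $B_j$ lies in some $D_i$ of comparable radius, and the first claim follows by doubling. The function $v=|u-u_\infty|/\epsilon$ shows that $\{|u-u_\infty|\ge\epsilon\}$ is negligible.

For (2), let $v\ge1$ on $E$ and $v_\infty=0$. For large $r$ we have $v_{B(x,2r)}\le1/2$. Then \eqref{eq:weak} gives $\kappa(r)\lesssim\|g_v\|_p^p\,r^p/\mu(B(x,r))$, and (2) follows from $\Rp<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
Let $u\in\Wdp(X)$. Since $\gamma$ almost surely does not hit a given polar set, we may assume that $u$ is Borel. Fix $k$ and put $B=B(x,\delta^{k-3})$. By quasicontinuity, there are open sets $U_j\subset B$ such that $\capp(U_j,2B)\to0$ and the restriction of $u$ to $B\setminus U_j$ is continuous. By \eqref{eq:upper}, $\gamma_k$ almost surely misses some $U_j$. Hence $u\circ\gamma$ is almost surely continuous on $(0,\infty)$.

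Suppose that $\Rp<\infty$. Bounded sets and the sets $\{|u-u_\infty|\ge1/n\}$ are negligible, and hence thin at infinity by Lemma \ref{lem:averages}. Theorem \ref{thm:wiener}(3) gives (2) and (3), with limit $u_\infty$.

Suppose that $\Rp=\infty$, and let $E$ be a non-polar Borel set. Choose $P_0\in\D_0$ and a non-polar compact set $K\subset E\cap P_0$. For $i\le0$, let $P_i\in\D_i$ contain $P_0$, and put $r_i=c(P_i)^{-\beta}$. By doubling, $\sum_{i\le0}r_i=\infty$. Lemma \ref{lem:compare} gives $C_0(K)>0$, and \eqref{eq:series} gives
\[
C_k(K)^{-\beta}=C_0(K)^{-\beta}+\sum_{k<i\le0}r_i,\qquad k<0 .
\]
For $k$ sufficiently negative we have $K\subset B(x,\delta^k)$ and $c(R_k)\approx c(P_{k+1})$. Then, by Lemma \ref{lem:compare},
\[
\kappa_k^\beta\gtrsim\left(\frac{C_k(K)}{c(R_k)}\right)^\beta\approx\frac{r_{k+1}}{C_0(K)^{-\beta}+\sum_{k<i\le0}r_i}.
\]
The sum of the right-hand side diverges by the Abel--Dini theorem. So $E$ is not thin at infinity, and $\gamma$ almost surely visits it at arbitrarily large times. In particular, this holds for every ball. Thus (2) fails, and (3) fails for every nonzero Lipschitz function with compact support.
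\end{proof}

\subsection{The strongest notion of limit}

A set can be thin at infinity without being negligible. To detect such sets, we add to $\gamma$ loops of constant intensity that stay far from $x$.

\begin{proof}[Proof of Theorem \ref{thm:universal}]
For $k\le0$, let $\mathcal V_k$ be the family of cubes of $\D_{k+3}$ that meet $B(x,\delta^k)\setminus B(x,\delta^{k+1})$. It has boundedly many members, and each $V\in\mathcal V_k$ satisfies
\[
2B_V^*\subset B(x,2\delta^k)\setminus B(x,\delta^{k+1}/2).
\]
Let $\mathcal V=\bigcup_{k\le0}\mathcal V_k$. These cubes cover $X\setminus B(x,\delta)$. The balls $2B_V^*$ form a locally finite family with bounded overlap. Since $\Rp<\infty$, we have $c(V)\to\infty$ along $\mathcal V$.

Let $V\in\mathcal V_k$. Its ancestor in $\D_{k+1}$ is a successor of $R_k$, so three links lead from $\xi_{R_k}$ to $\xi_V$. We obtain $\gamma^*$ by inserting a detour at the beginning of $\gamma_k$ for each $V\in\mathcal V_k$. The detour follows these links, runs through $\Gamma_{V,1}$ and returns. The new cascades are independent, and the enlarged piece is again parametrized by $[2^{-k},2^{1-k}]$.

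Let $E$ be a negligible Borel set, with $v\ge1$ on $E$ and $v_\infty=0$. By Lemma \ref{lem:averages}, $\sum_{k\le0}\kappa_k^\beta<\infty$. By \eqref{eq:upper} and Proposition \ref{prop:loop}(1), the piece $\gamma_k$ and the links leading to the cubes of $\mathcal V_k$ meet $E$ with probability $\lesssim\kappa_{k-3}^\beta$. For all but finitely many $V$ we have $c(V)\ge1$ and $v_{2B_V^*}\le1/2$. For these, Proposition \ref{prop:loop}(2) and \eqref{eq:weak} give
\[
\PP(\Gamma_{V,1}\text{ meets }E)\lesssim\capp_V(E)\lesssim\int_{2B_V^*}g_v^p\,d\mu .
\]
All these probabilities are summable. So almost surely $\gamma^*(t)\notin E$ for all large $t$. Taking $E$ to be a ball shows that $\gamma^*$ tends to infinity.

Next, let $E$ be a Borel set that is not negligible. We claim that
\begin{equation}\label{eq:diverge}
\sum_{V\in\mathcal V}\capp_V(E\cap V)=\infty .
\end{equation}
Otherwise there are functions $v_V\ge0$, at least $1$ on $E\cap V$ and zero outside $2B_V^*$, with $\sum_V\|g_{v_V}\|_p^p<\infty$. Let $v$ be their sum plus a nonnegative, compactly supported Lipschitz function equal to $1$ on $B(x,\delta)$. By bounded overlap, $v\in\Wdp(X)$, and $v\ge1$ on $E$. By \eqref{eq:friedrichs},
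\[
(v_V)_{2B_V^*}\lesssim c(V)^{-1/p}\|g_{v_V}\|_p\to0.
\]
Each ball $2B_V^*$ meets boundedly many of the others, all of comparable measure. Hence $v_{2B_V^*}\to0$, and $v_\infty=0$ by Lemma \ref{lem:averages}. This makes $E$ negligible, a contradiction.

By \eqref{eq:diverge}, Proposition \ref{prop:loop}(3) and the second Borel--Cantelli lemma, almost surely infinitely many of the loops $\Gamma_{V,1}$ meet $E$. This proves (1).

For $u\in\Wdp(X)$, the set $\{|u-u_\infty|\ge1/n\}$ is negligible. After adding a polar set it is a negligible Borel set, so (1) implies (2).

Finally, let a Borel function $f$ tend to a constant $a$ almost surely along $\gamma^*$. By (1), each set $\{|f-a|\ge1/n\}$ is negligible. Let $v_n\ge1$ on this set, with $(v_n)_\infty=0$. If $\zeta$ has property (2), then almost surely $v_n(\zeta(t))\to0$ for every $n$. Hence $f(\zeta(t))\to a$ almost surely, which proves (3).
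\end{proof}

\end{document}
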